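\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[CR structures on open manifolds]{Cauchy-Riemann structures on open contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\T{\mathbb{T}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\newcommand\fg{\mathfrak{g}}
\newcommand\ft{\mathfrak{t}}
\newcommand\Int{\operatorname{int}}

\begin{document}

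\begin{abstract}
We prove that every cooriented contact structure on an open manifold, of any
dimension, underlies an integrable strongly pseudoconvex CR structure, which
may be taken to be Sasakian. In particular, a closed contact manifold becomes
Sasakian when one point is removed. For Levi forms of any signature, we show
that each complex structure adapted to the contact distribution of an open
manifold can be deformed to an integrable one.
\end{abstract}

\maketitle

\section{Introduction}

A real hypersurface in a complex manifold inherits a field of hyperplanes,
consisting of its complex tangent vectors, and a complex structure on each of
these hyperplanes. Together they form its Cauchy-Riemann structure. When the
hypersurface is strongly pseudoconvex, the hyperplane field is a contact
distribution, and a basic existence problem is to decide which contact
distributions occur in this way. A contact distribution always carries
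complex structures with positive Levi form, and in dimension three nothing
more is required. In higher dimensions the complex structure must also
satisfy an overdetermined system of integrability equations.

On a closed manifold these equations often have no solution. A closed
strongly pseudoconvex CR manifold of dimension at least five embeds in some
$\C^N$ \cite{BdM} and bounds a complex variety there \cite{HL}, and this
restricts even its cohomology ring. For example, the tori of odd dimension at
least five are contact manifolds \cite{Bo}, but they carry no strongly
pseudoconvex CR structure \cite{PP}. Sasakian structures, for which the CR
structure is also invariant under a Reeb flow, are more restricted still.

This paper solves the existence problem on open manifolds. We show that there
is no obstruction: \emph{every cooriented contact structure on an open
manifold underlies a Sasakian structure}. No hypothesis is made on the
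dimension, on the topology, which may be infinite, or on the contact
structure, which may be overtwisted. Thus all the obstructions on a closed
manifold disappear when a single point is deleted. We also treat indefinite
Levi forms, and we determine when an open contact manifold can be immersed as
a Levi nondegenerate hypersurface in a given complex manifold.

The material is arranged in five further sections. Section~\ref{sec:CR} reviews
CR structures and Haefliger's theorem on foliations of open manifolds.
Section~\ref{sec:imm} concerns contact immersions between manifolds of equal
dimension and their action on CR structures. In Section~\ref{sec:haef} we
realize every complex vector bundle of rank $n$ over a complex of dimension
$2n$ as the normal bundle of a holomorphic Haefliger structure, and in
Section~\ref{sec:pot} we provide such a structure with an invariant K\"ahler
potential. The main theorems are stated and proved in Section~\ref{sec:main}.

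The closest earlier work on CR structures is that of Jacobowitz and Landweber
\cite{JL}. They deform an almost CR structure to an integrable one when the
homology of the manifold vanishes above roughly the middle dimension. Their
deformation changes the hyperplane field and gives no control of the Levi
form. It adapts the method of Haefliger \cite{H1,H2}, which Landweber
\cite{La} and Adachi \cite{Ad} had applied to complex structures. The recent
preprint \cite{GLA} proves that every almost complex structure on an open
manifold is homotopic to a complex one, by realizing bundles of rank $n$ over
complexes of dimension $2n-1$. Sasakian structures require dimension $2n$, so
Section~\ref{sec:haef} gives a complete proof; the use of torus actions and
parametrized spectra for this purpose is due to \cite{GLA}. The linear
foliations in that section are of the kind studied in \cite{Me}, and the
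approximation of a compact group by finite subgroups is a familiar device
(see \cite{Fe}). The $h$-principle of Section~\ref{sec:imm} rests on Gromov's
local theorem \cite{Gr} and is essentially known: the compression of an open
contact manifold by contact immersions appears in
\cite[Corollary~4.2.7]{Mu}. We prove the form of it that we need.

\subsection{Notation}

A manifold is \emph{open} if it is connected, noncompact and without
boundary. Unless we say otherwise, $M$ is an open manifold of dimension
$2n+1\ge3$, with a cooriented contact distribution $H=\ker\eta$, and $T$ is the
Reeb field of $\eta$. We use two standard facts (see \cite{Ph,EM}): $M$ has
a Morse exhaustion function without local maxima, and $M$ deformation
retracts onto a subcomplex of dimension at most $2n$ of a triangulation.

A \emph{domain} is a compact submanifold of codimension zero with smooth
boundary. ``Near $K$'' means on some neighbourhood of $K$. A map is
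\emph{$k$-connected} if its homotopy fibres are $(k-1)$-connected.

Points of $\R^{2n+1}$ are written $(q,p,y)$, where
$y=(z,q_2,p_2,\dots,q_n,p_n)$, and the standard contact form is
\[
   \eta_0=\beta-p\,dq\,,\qquad \beta=dz-\sum_{j=2}^n p_j\,dq_j\,.
\]
Lines parallel to the $p$-axis are called \emph{vertical}.

\section{CR structures}
\label{sec:CR}

\subsection{Adapted complex structures}

\begin{definition}
A complex structure $J$ on the bundle $H$ is \emph{adapted} if
$d\eta(JX,JY)=d\eta(X,Y)$ for all $X,Y\in H$. Its \emph{Levi form} is the
nondegenerate Hermitian form $d\eta(X,JY)$. It is a \emph{CR structure}, or is
\emph{integrable}, if the $i$-eigenbundle of $J$ in $H\otimes\C$ is
involutive. A CR structure is \emph{strongly pseudoconvex} if its Levi form is
positive. It is \emph{Sasakian} if, in addition, it is preserved by the Reeb
field of some positive multiple of $\eta$.
\end{definition}

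The adapted complex structures with positive Levi form are the sections of a
bundle with contractible fibre. In particular they exist.

We shall use the following local models. Let $\varphi$ be a smooth strictly
plurisubharmonic function on an open set $\Omega\subset\C^n$, and on
$\Omega\times\R$ put
\begin{equation}
\label{eq:model}
   \eta_\varphi=dt+i(\bar\partial\varphi-\partial\varphi)\,.
\end{equation}
The kernel of $\eta_\varphi$ projects isomorphically to $T\Omega$, and so
acquires a complex structure. Since $d\eta_\varphi=2i\partial\bar\partial\varphi$
is a K\"ahler form, this structure is Sasakian, with Reeb field
$\partial/\partial t$. If $\gamma$ is a local biholomorphism and
$\varphi'\circ\gamma=\varphi$, then $\gamma\times\mathrm{id}$ preserves both the
contact forms and the CR structures.

\begin{definition}
A \emph{formal CR structure} on a real vector bundle of rank $2n+1$ consists of
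a cooriented hyperplane subbundle, a complex structure on it, and a
nondegenerate Hermitian form on it.
\end{definition}

An adapted complex structure and its Levi form determine a formal CR structure
on $TM$. Its homotopy class does not depend on the choice of $\eta$.

\subsection{Haefliger cocycles}

Let $\cG$ be a pseudogroup of diffeomorphisms of a manifold $W$. A
\emph{$\cG$-cocycle} $\sigma$ on a space $X$ consists of an open cover
$\{X_a\}$, continuous maps $f_a:X_a\to W$, and germs $\gamma_{ab}(x)$ of elements
of $\cG$ taking $f_b(x)$ to $f_a(x)$. The germs are required to satisfy the cocycle
identity and, locally in $x$, to come from a single element of $\cG$. The
\emph{normal bundle} $\nu(\sigma)$ is obtained by gluing the bundles $f_a^*TW$
by the differentials of the $\gamma_{ab}$. It inherits every $\cG$-invariant
structure on $TW$. When $X$ is a manifold and the $f_a$ are smooth
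submersions, $\sigma$ is a \emph{$\cG$-foliation}, and the differentials $df_a$
define an epimorphism $d\sigma:TX\to\nu(\sigma)$.

\begin{theorem}[Haefliger \cite{H1,H2}]
\label{thm:haefliger}
Let $\sigma$ be a $\cG$-cocycle on an open manifold $X$, and let
$\mu:TX\to\nu(\sigma)$ be an epimorphism. Then there are a $\cG$-cocycle on
$X\times[0,1]$, with restrictions $\sigma_t$ to $X\times\{t\}$, and a continuous
family of epimorphisms $\mu_t:TX\to\nu(\sigma_t)$, such that
$(\sigma_0,\mu_0)=(\sigma,\mu)$, the cocycle $\sigma_1$ is a $\cG$-foliation, and
$\mu_1=d\sigma_1$.
\end{theorem}

If $\dim X=\dim W$, a $\cG$-foliation is an atlas with transition maps in $\cG$.

Let $\Gamma_n$ be the pseudogroup of local biholomorphisms of $\C^n$. Its
cocycles are classified by maps to a space $B\Gamma_n$, and the normal bundle
defines a map $B\Gamma_n\to BU(n)$.

\begin{theorem}[Landweber \cite{La}, Adachi \cite{Ad}; see also \cite{JL}]
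\label{thm:LA}
The map $B\Gamma_n\to BU(n)$ is $(n+1)$-connected.
\end{theorem}

\section{Contact immersions}
\label{sec:imm}

Let $(M',H'=\ker\eta')$ be a contact manifold of the same dimension as $M$. A
\emph{contact immersion} is a local diffeomorphism that preserves the
cooriented contact distributions. A \emph{formal contact immersion} is a bundle
map $F:TM\to TM'$, bijective on fibres, which takes $H$ to $H'$, preserves the
coorientations, and pulls $d\eta'|_{H'}$ back to a positive multiple of
$d\eta|_H$. It is \emph{holonomic} where it is the differential of a contact
immersion.

\subsection{A local model}

Unlike an embedding, a contact immersion can press a thick layer against a
hypersurface while hardly moving it sideways.

\begin{lemma}
\label{lem:press}
Let $h(q,y)$ be a smooth function with compact support, let
$C\subset\{p\ge h\}$ be compact, and let $V$ be a neighbourhood of the vertical
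projection of $C$ to the graph of $h$. Then there is a contact immersion $w$
into $\R^{2n+1}$, defined near $\{p\le h\}\cup C$, such that $w$ is the identity
near $\{p\le h\}$ and $w(C)\subset V$.
\end{lemma}

\begin{proof}
Suppose first that $h=0$. Choose $a>0$ with $C\subset\{p<a\}$, and let
$0<\epsilon<a$. In the cylinder with coordinates $(q,p)\in\R/\Z\times\R$, attach
to the upper edge of the annulus $\{0\le p\le\epsilon/2\}$ a thin immersed tongue
which winds many times round a small ring in $\{\epsilon/2<p<\epsilon\}$. The
result is an immersed annulus, and we choose the length of the tongue so that
its area, counted with multiplicity, is $a$. By Moser's theorem on area forms,
it can be parametrized by an area preserving immersion
\[
   \R/\Z\times[0,a]\longrightarrow\R/\Z\times[0,\epsilon)
\]
which is the identity near $p=0$. Let $(Q,P)$ be its lift to $\R\times[0,a]$.
Then $P\,dQ-p\,dq=dS$, where $S=0$ near $p=0$. The functions $Q-q$ and $S$ are
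periodic in $q$, and hence bounded. For $\delta>0$, define $w$ on $\{0\le p<a\}$ by
\[
   (q,p,z)\longmapsto
   \bigl(\delta\,Q(q/\delta,p),\;P(q/\delta,p),\;z+\delta\,S(q/\delta,p)\bigr),
\]
leaving the other coordinates fixed, and extend it by the identity to
$\{p\le0\}$. Then $w^*\eta_0=\eta_0$. For $p\ge0$, the distance from $w(q,p,y)$ to
$(q,0,y)$ is at most $\epsilon+O(\delta)$. Choosing first $\epsilon$ and then
$\delta$ small gives $w(C)\subset V$.

For general $h$, let $\psi_q$ be the contact isotopy of $(\R^{2n-1},\beta)$ with
time variable $q$ and Hamiltonian $h$. Thus
$\beta(\partial_q\psi_q)=h(q,\psi_q)$ and $\psi_q^*\beta=\lambda\beta$, where
$\lambda=\lambda(q,y)>0$. The diffeomorphism
\[
   \Psi(q,p,y)=\bigl(q,\;h(q,\psi_q(y))+\lambda p,\;\psi_q(y)\bigr)
\]
satisfies $\Psi^*\eta_0=\lambda\eta_0$. It takes vertical lines to vertical lines
and $\{p\le0\}$ onto $\{p\le h\}$. Conjugation by $\Psi$ reduces the lemma to
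the first case.
\end{proof}

\subsection{Compression of domains}

\begin{lemma}
\label{lem:self}
Let $A\subset M$ be a domain and let $K\subset\Int A$ be compact. Then there is a
contact immersion of a neighbourhood of $A$ into $\Int A$ which is the identity
near $K$.
\end{lemma}

\begin{proof}
Write $A=\{\rho\le0\}$, where $\rho$ is a smooth exhaustion function on $M$ with
$d\rho\ne0$ on $\partial A$. Let $\Sigma$ be the compact set of points of
$\partial A$ at which $d\rho|_H=0$. On $\Sigma$ we have $T\rho\ne0$. Let $X$ be a
contact vector field with compact support in $M\setminus K$ such that
$\eta(X)=-c\,T\rho$ near $\partial A$. Since $X-\eta(X)T$ lies in $H$, we have
$X\rho=-c\,(T\rho)^2$ on $\Sigma$. Fix $c$ so large that $X\rho<-1$ on $\Sigma$.

At a point of $\partial A\setminus\Sigma$ there is a Darboux chart in which
$\partial\rho/\partial p>0$, because the linear symplectic group is transitive on
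nonzero vectors. We can therefore cover the compact set
$\partial A\cap\{X\rho\ge-1\}$ by the interiors of closed coordinate boxes
$R_1,\dots,R_m$, in each of which $\partial\rho/\partial p>0$, with $\rho<0$ on
the bottom face and $\rho>0$ on the top face. Choose smooth functions
$\chi_j\ge0$, supported in $\Int R_j$, such that
\[
    X\rho<-1+\chi_1+\dots+\chi_m \quad\text{on }\partial A\,.
\]
For $\tau>0$ and $0\le k\le m$ set
\[
    A_k=\{\rho\le\tau(-1+\chi_1+\dots+\chi_k)\}\,.
\]
If $\tau$ is small, then $K\subset A_0\subset\Int A$, and the time $\tau$ flow
$\phi_\tau$ of $X$ maps $A$ into $\Int A_m$. Moreover $A_{k-1}\cap R_k$ is the part
of $R_k$ below the graph of a smooth function, which we extend to a function
with compact support on $\R^{2n}$.

The closure $C_k$ of $A_k\setminus A_{k-1}$ is a compact subset of $\Int R_k$.
Apply Lemma~\ref{lem:press} near $C_k$ and use the identity near $A_{k-1}$. This
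gives a contact immersion $r_k$, defined near $A_k$, which is the identity near
$A_{k-1}$ and maps $A_k$ into any prescribed neighbourhood of $A_{k-1}$. Choose
$r_1,r_2,\dots$ in this order, so that $r_1\circ\dots\circ r_k$ is defined near
$A_k$ and takes values in $\Int A$. Then
$r_1\circ\dots\circ r_m\circ\phi_\tau$ is the required map.
\end{proof}

\begin{corollary}
\label{cor:collar}
Let $A\subset\Int A'$ be domains such that $A'\setminus\Int A$ is a collar
$\partial A\times[0,1]$, and let $K\subset\Int A$ be compact. Then there is a
contact immersion of a neighbourhood of $A'$ into $\Int A$ which is the identity
near $K$.
\end{corollary}

\begin{proof}
Extend the collar slightly at both ends, and let $A^t$ be the domain bounded by
$\partial A\times\{t\}$. By continuity, the map that Lemma~\ref{lem:self} gives
for $A^t$ sends a neighbourhood of $A^{t+\delta}$ into $\Int A^{t-\delta}$, for some
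$\delta=\delta(t)>0$. Take a partition $0=t_0<\dots<t_l=1$ such that each
$[t_{i-1},t_i]$ lies in one of the intervals $(t-\delta(t),t+\delta(t))$, and
compose the corresponding maps.
\end{proof}

\subsection{The $h$-principle}

We need Gromov's local $h$-principle in its relative form.

\begin{theorem}[{\cite[\S3.4.3]{Gr}, \cite[\S16.1]{EM}}]
\label{thm:local}
Let $A\subset M$ be a domain, possibly empty, and let $D$ be an embedded disc of
positive codimension attached transversally to $A$ along $\partial D$. A formal
contact immersion which is holonomic near $A$ is homotopic, relative to $A$, to
one which is holonomic near $A\cup D$.
\end{theorem}

\begin{theorem}
\label{thm:hp}
Every formal contact immersion of the open manifold $M$ into $M'$ is homotopic
to the differential of a contact immersion.
\end{theorem}

\begin{proof}
Exhaust $M$ by sublevel sets $\emptyset=M_0\subset M_1\subset\cdots$ of a Morse
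function without local maxima, with one critical point at each step. Then
$M_{j+1}$ deformation retracts onto $K_j=M_j\cup D_j$, where $D_j$ is a disc of
dimension at most $2n$. Every neighbourhood of $K_j$ contains a domain $A$ such
that $K_j\subset\Int A$ and $M_{j+1}\setminus\Int A$ is a collar.

Suppose that $F$ is holonomic near $M_j$. By Theorem~\ref{thm:local}, after a
homotopy relative to $M_j$ we have $F=dg$ on a neighbourhood of $K_j$.
Corollary~\ref{cor:collar} gives a contact immersion $r$ of a neighbourhood of
$M_{j+1}$ into that neighbourhood, equal to the identity near $K_j$. The formal
contact immersions $d(g\circ r)$ and $F$ are sections of a fibre bundle, and
they agree on $K_j$. They are therefore homotopic relative to $K_j$ over a
sublevel set slightly larger than $M_{j+1}$. Extending this homotopy to $M$
makes $F$ holonomic near $M_{j+1}$.

The homotopy at the $j$-th step is stationary on $M_j$, so the steps can be
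concatenated to a homotopy on $M$.
\end{proof}

\subsection{The action on CR structures}

If $J'$ is adapted to $H'$ and $F$ is a formal contact immersion, then $F^*J'$ is
adapted to $H$. If $F=dg$, then $g^*J'$ is locally isomorphic to $J'$.

\begin{proposition}
\label{prop:pullback}
Let $J$ be adapted to $H$, and let $J'$ be adapted to a second contact
distribution $H'$ on $M$. Suppose that their formal CR structures are
homotopic. Then there is a contact immersion $g:(M,H)\to(M,H')$, homotopic to
the identity as a map, such that $g^*J'$ is homotopic to $J$ through complex
structures adapted to $H$.
\end{proposition}

\begin{proof}
The homotopy of formal CR structures is induced by a path of automorphisms of
the bundle $TM$ starting at the identity. Its endpoint $F$ takes $H$, $J$ and the
Levi form of $J$ to the corresponding objects for $J'$. Hence $F$ is a formal
contact immersion covering the identity, and $F^*J'=J$. Let $F_t$ be a homotopy
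from $F$ to some $dg$, as in Theorem~\ref{thm:hp}. Then $F_t^*J'$ joins $J$ to
$g^*J'$.
\end{proof}

\section{Normal bundles of holomorphic cocycles}
\label{sec:haef}

The result of this section is Proposition~\ref{prop:realize}. By
Theorem~\ref{thm:LA}, the lifting problem that it solves lies in the stable
range, where a transfer reduces it to a torus and a finite group.

\subsection{Stable sections}

We use parametrized spectra as in \cite{MS}. Let $S_B$ be the sphere spectrum
over $B$. A spectrum $\cC$ over $B$ defines a twisted cohomology theory on spaces
$i:P\to B$, whose group in degree zero is $[S_P,i^*\cC]$. A map $g:Z\to B$,
converted to a fibration, gives a cofibre sequence
\[
   \Sigma_B^\infty Z_+\longrightarrow S_B
   \stackrel{e(g)}{\longrightarrow}\cC(g)\,.
\]
The fibre of $\cC(g)$ is the suspension spectrum of the unreduced suspension of
the fibre of $g$. We call $e(g)$ the \emph{Euler class}. A \emph{stable section of $g$
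over $P$} is a right homotopy inverse of the pull-back of the first arrow to $P$.
It exists if and only if $i^*e(g)=0$, and in particular whenever $i$ lifts to $Z$.
The converse holds in a range of dimensions.

\begin{theorem}[{Klein--Williams \cite[\S3]{KW}}]
\label{thm:KW}
Let $g$ be $(n+1)$-connected, and let $P$ be a CW complex of dimension at most
$2n+1$. If $i^*e(g)=0$, then $i$ lifts to $Z$ up to homotopy.
\end{theorem}

\begin{remark}
\label{rem:stable}
We record three standard properties.
\begin{enumerate}
\item[(a)] If $g$ has a stable section over $P$, and $x:S_B\to\cC$ is a twisted class
with $g^*x=0$, then $i^*x=0$. Indeed, $g^*x$ is adjoint to the composite
$\Sigma_B^\infty Z_+\to S_B\to\cC$, which we may pull back to $P$ and precompose with
the section.
\item[(b)] If $Z'\to Z$ is $k$-connected and $\dim P\le k$, then a stable section
of $Z\to B$ over $P$ lifts to one of $Z'\to B$, by obstruction theory.
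\item[(c)] If $g$ is a bundle with compact Lie structure group acting smoothly on a
closed fibre $F$, there is a transfer $S_B\to\Sigma_B^\infty Z_+$ whose
composite with the projection to $S_B$ has degree $\chi(F)$ on each fibre
\cite{BG,MS}.
\end{enumerate}
\end{remark}

\subsection{Reduction to a torus and a finite group}

For the rest of this section, $P$ is the $2n$-skeleton of $BU$ in the Schubert
cell structure. It is a finite complex with cells of even dimension only, and it
is also the $2n$-skeleton of $BU(n)$.

Let $\T\subset U(n)$ be the diagonal torus, and let $N=\T\rtimes S_n$ be its
normalizer. Let $\T_m\subset\T$ consist of the elements of order dividing $m$, and
put $N_m=\T_m\rtimes S_n$. The unions $\T_\infty$ and $N_\infty$ of these finite
groups are given the discrete topology. For $m\le\infty$, let $Z_m$ be the double
mapping cylinder of
\[
     B\T\longleftarrow B\T_m\longrightarrow BN_m\,.
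\]
It maps to $BN$, and hence to $BU(n)$.

\begin{lemma}
\label{lem:Zm}
For some finite $m$, the map $Z_m\to BU(n)$ has a stable section over $P$.
\end{lemma}

\begin{proof}
The homotopy fibre of $B\T_\infty\to B\T$ is $K(\Q^n,1)$, and so is that of
$BN_\infty\to BN$. The homotopy fibre of $g:Z_\infty\to BN$ is the double mapping
cylinder of the homotopy fibres of its three parts. It is therefore obtained by
attaching $n!$ cones to $K(\Q^n,1)$. Its reduced integral homology is a rational
vector space, so the fibres of $\cC(g)$ are rational spectra. By
Remark~\ref{rem:stable}(c), pull-back along the finite covering $B\T\to BN$ is
then injective on cohomology with coefficients in $\cC(g)$. This covering lifts
to $Z_\infty$, so $e(g)=0$, and $g$ has a stable section over $BN$.

Since $\chi(U(n)/N)=1$, Remark~\ref{rem:stable}(c) also shows that $BN\to BU(n)$ has
a stable section. Pushing the first section forward to $BU(n)$ and composing, we
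obtain a stable section of $Z_\infty\to BU(n)$. Now $Z_\infty$ is the homotopy colimit
of the spaces $Z_{k!}$. As $P$ is finite, the restriction of the section to $P$
factors through one of them.
\end{proof}

\subsection{A linear foliation}

Fix $m$ as in Lemma~\ref{lem:Zm}. Let $\psi^\ell$ be the Adams operation, and let
$\phi_\ell:BU\to BU$ represent the operation $x\mapsto x+n\,\psi^\ell x$ on reduced
$K$-theory.

\begin{lemma}
\label{lem:linear}
Let $\ell$ be a positive multiple of the order of $N_m$. Then there is a
$(2n+1)$-connected map $Z'\to Z_m$ such that the composite
\[
   Z'\longrightarrow Z_m\longrightarrow BU(n)\longrightarrow BU
   \stackrel{\phi_\ell}{\longrightarrow}BU
\]
lifts to $B\Gamma_n$ up to homotopy.
\end{lemma}

\begin{proof}
Put $r=n(n+1)$. Let $\T$ act on $\C^r=(\C^{n+1})^n$, the $j$-th circle acting on the
$j$-th block with weights $(1,\ell,\dots,\ell)$. In the space of diagonal $r\times r$
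matrices, let $\ft$ be the complex span of the generators of this action. A nonzero
element of $\ft$ has at least $n+1$ nonzero entries. Thus each $n$-dimensional
coordinate subspace injects into the quotient by $\ft$. A generic subspace of
codimension $n$ in the quotient meets all their images trivially. Hence there is a
space $\fg\supset\ft$ of diagonal matrices, of dimension $r-n$, every nonzero element
of which has at least $n+1$ nonzero entries.

Let $U\subset\C^r$ be the set of points with at most $n$ vanishing coordinates. Its
complement has complex codimension $n+1$, so $U$ is $2n$-connected. For $u\in U$ the
map $\xi\mapsto\xi u$ is injective on $\fg$. These commuting linear vector fields
therefore define a holomorphic foliation of $U$ of codimension $n$. The group $\T$
preserves each leaf, and the tangent bundle of the foliation is equivariantly trivial.

The foliation induces a $\Gamma_n$-cocycle on $U_\T=E\T\times_\T U$, as follows. The
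maps $f_a$ are local sections of the principal bundle $E\T\times U\to U_\T$, followed
by transverse holomorphic coordinates on $U$. Two sections differ by a continuous
function $t_{ab}$ with values in $\T$, and $\gamma_{ab}(x)$ is the germ that $t_{ab}(x)$
induces in the transverse coordinates. Locally these germs come from a single map,
because elements of $\T$ near the identity move points within their plaques. If $E$ is
the universal bundle of rank $n$, the normal bundle of this cocycle has class
\begin{equation}
\label{eq:class}
      E+n\,\psi^\ell E-(r-n)=E+n(\psi^\ell E-n)\,.
\end{equation}

Let $u_0\in U$ be the point equal to $(0,1,\dots,1)$ in each block. It is fixed by
$\T_m$, since $m$ divides $\ell$. Varying the first coordinate of each block gives a
transversal at $u_0$, on which $\T_m$ acts by the standard representation. So the map
\[
    B\T_m=E\T/\T_m\longrightarrow U_\T\,,\qquad [x]\longmapsto[x,u_0]\,,
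\]
pulls our cocycle back to the one defined by the linear action of $\T_m$ on the germ
$(\C^n,0)$. The latter is also the pull-back of the cocycle on $BN_m$ defined by the
linear action of $N_m$. We thus obtain a $\Gamma_n$-cocycle on the double mapping
cylinder $Z'$ of $U_\T\leftarrow B\T_m\to BN_m$. The projection $U_\T\to B\T$ has fibre
$U$, so it induces a $(2n+1)$-connected map $Z'\to Z_m$.

It remains to see that the normal bundle has class \eqref{eq:class} on all of $Z'$. On
$BN_m$ the normal bundle is $E$, and $\psi^\ell E=n$ because $\gamma^\ell=1$ for every
$\gamma\in N_m$. So the two classes agree on both ends of $Z'$. Since
$K^{-1}(B\T_m)=0$ \cite{At}, the Mayer-Vietoris sequence shows that they agree on $Z'$.
\end{proof}

\subsection{Realization of bundles}

\begin{proposition}
\label{prop:realize}
Every complex vector bundle of rank $n$ over a CW complex of dimension at most $2n$ is
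the normal bundle of a $\Gamma_n$-cocycle.
\end{proposition}

\begin{proof}
The map $BU(n)\to BU$ is $(2n+1)$-connected. Hence stably isomorphic bundles of rank
$n$ over such a complex are isomorphic, and it suffices to lift $P\to BU$ to
$B\Gamma_n$. By Theorem~\ref{thm:LA}, the map $B\Gamma_n\to BU$ is $(n+1)$-connected.
Let $e$ be the restriction of its Euler class to $P$. By Theorem~\ref{thm:KW}, we need
only show that $e=0$.

Let $\ell$ be as in Lemma~\ref{lem:linear}, and take $\phi_\ell$ to be cellular, so that
it maps $P$ to $P$. The pull-back of the Euler class to $BU(n)$ by $\phi_\ell$ vanishes
on $Z'$. By Lemma~\ref{lem:Zm} and Remark~\ref{rem:stable}(b), the map $Z'\to BU(n)$ has
a stable section over $P$. Remark~\ref{rem:stable}(a) now gives $\phi_\ell^*e=0$.

The map $\phi_\ell$ multiplies $\pi_{2k}(BU)=\Z$ by $1+n\ell^k$. Set
\[
      d(\ell)=\prod_{k=1}^n(1+n\ell^k)\,.
\]
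After $d(\ell)$ is inverted, $\phi_\ell$ is an isomorphism on the homotopy groups of $BU$
through degree $2n+1$, and therefore on $H_*(P)$. So the relative homology of
$\phi_\ell:P\to P$ is annihilated by a power of $d(\ell)$. The same is true of its
relative twisted cohomology, by the Atiyah-Hirzebruch spectral sequence, which has
finitely many columns and constant coefficients since $P$ is finite and simply
connected. As $\phi_\ell^*e=0$, the class $e$ comes from the relative group. Hence a
power of $d(\ell)$ annihilates $e$.

The same argument applies to $\ell'=\ell\,d(\ell)$. Since $d(\ell')\equiv1$ modulo
$d(\ell)$, we conclude that $e=0$.
\end{proof}

\section{Transverse K\"ahler potentials}
\label{sec:pot}

A transversely holomorphic foliation need not carry any invariant metric. We show that,
up to homotopy, it can nevertheless be given an invariant strictly plurisubharmonic
function.

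\subsection{Germs of potentials}

For an open ball $B\subset\C^n$, let $\cS_B\to B$ be the space of germs of smooth
strictly plurisubharmonic functions, with the sheaf topology. This space is not
Hausdorff, but we use it only as the target of continuous maps.

\begin{lemma}
\label{lem:germs}
Every map $s:S^k\to\cS_B$ with $0\le k\le2n-1$ is null-homotopic.
\end{lemma}

\begin{proof}
Let $f:S^k\to B$ be the projection of $s$. There are finitely many compact sets $X_a$,
whose interiors cover $S^k$, and strictly plurisubharmonic functions $\varphi_a$, defined
near $f(X_a)$, such that $s(x)$ is the germ of $\varphi_a$ at $f(x)$ for $x\in X_a$. In
particular $\varphi_a=\varphi_b$ near $f(X_a\cap X_b)$. Let $D_x$ be the open ball of
radius $2\epsilon$ about $f(x)$. For small $\epsilon$ we have $\overline D_x\subset B$, and
all the $\varphi_a$ with $x\in X_a$ are defined and equal near $\overline D_x$. Call their
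common restriction $\varphi_x$.

For a smooth function $\theta$ with values in $[0,1]$, put
\[
      \varphi_x^\theta=(1-\theta)\,\varphi_x+\theta\,|\zeta|^2\,,
\]
where $\zeta$ is the coordinate on $\C^n$. If the first and second derivatives of $\theta$
are small enough, then every $\varphi_x^\theta$ is strictly plurisubharmonic on $D_x$. For
such $\theta$, and any continuous $f'$ with $|f'-f|<2\epsilon$, let $s(\theta,f')$ send $x$
to the germ of $\varphi_x^\theta$ at $f'(x)$. This map is continuous, and linear
interpolation shows that its homotopy class does not depend on $f'$. We have $s(0,f)=s$.
The map $s(1,f)$ factors through $B$, so it is null-homotopic.

Choose smooth functions $\chi_1,\dots,\chi_l\ge0$, with sum at most $1$ and equal to $1$ on
$\bigcup_xD_x$, such that $\chi_i$ is supported in an open ball $b_i$ of diameter less than
$\epsilon$. For each $i$ there is a map $f_i$ with $|f_i-f|<2\epsilon$ which misses $b_i$.
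Indeed, since $k<2n$, a smooth approximation to $f$ misses a point of $b_i$, and we project
radially from that point to $\partial b_i$. If $\theta'-\theta$ is a multiple of $\chi_i$,
then $s(\theta,f_i)=s(\theta',f_i)$, and so $s(\theta,f)\simeq s(\theta',f)$.

For $L$ large, all the functions
\[
     \theta=\frac{j+\chi_1+\dots+\chi_i}{L}\,,\qquad 0\le j<L\,,\quad 0\le i\le l\,,
\]
have small derivatives. On $\bigcup_xD_x$ they lead from $0$ to $1$ by steps of the kind
just considered. Hence $s\simeq s(1,f)$.
\end{proof}

\subsection{Sasakian structures in a formal class}

\begin{proposition}
\label{prop:weak}
Every formal CR structure on $TM$ with positive Hermitian form is homotopic to that of a
Sasakian structure on some contact distribution on $M$.
\end{proposition}

\begin{proof}
Let $E$ be the complex bundle of rank $n$ in the formal structure, and let $K\subset M$ be
a subcomplex of dimension at most $2n$ onto which $M$ deformation retracts. By
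Proposition~\ref{prop:realize} and Theorem~\ref{thm:haefliger}, applied to a projection
$TM\to E$, there is a $\Gamma_n$-foliation $\cF$ of $M$ with normal bundle isomorphic to $E$.

Let $\pi:\cS\to M$ be the space of germs of functions which are constant along $\cF$ and
strictly plurisubharmonic in the transverse coordinates. By a \emph{box} we mean a
foliation chart $B\times I$, with $B$ a ball and $I$ an open interval. Over a box, $\cS$ is
homeomorphic to $\cS_B\times I$.

Choose covers $\cU_0,\dots,\cU_{2n}$ of $M$ by boxes, each a star refinement of the next,
such that any two $\cU_{2n}$-close maps into $M$ are homotopic. Subdivide $K$ so that each
simplex lies in a member of $\cU_0$. We construct $s:K\to\cS$ one skeleton at a time, so that
$\Delta\cup\pi s(\Delta)$ lies in a member of $\cU_k$ for each $k$-simplex $\Delta$. At a
vertex, take any germ over it. If $s$ has been defined on $\partial\Delta$, then
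$\Delta\cup\pi s(\partial\Delta)$ lies in the star of a member of $\cU_{k-1}$, and hence in a
member of $\cU_k$. Lemma~\ref{lem:germs} extends $s$ to $\Delta$, with values over that box.
Composing with the retraction, we obtain $s:M\to\cS$ such that $f=\pi s$ is homotopic to the
identity.

There is now a countable open cover $\{X_a\}$ of $M$ such that, for $x\in X_a$, $s(x)$ is the
germ at $f(x)$ of $\varphi_a\circ\zeta_a$. Here $\zeta_a$ is a transverse coordinate map, and
$\varphi_a$ is strictly plurisubharmonic on an open set $\Omega_a\subset\C^n$. The transition
germs $\gamma_{ab}(x)$ of $\cF$ at $f(x)$ satisfy $\varphi_a\circ\gamma_{ab}(x)=\varphi_b$.

Let $W$ be the disjoint union of the models $\Omega_a\times\R$ of \eqref{eq:model}, and let
$\cG$ be the pseudogroup preserving their contact forms and CR structures. The maps
$(\zeta_a\circ f,0)$ and the germs $\gamma_{ab}\times\mathrm{id}$ form a $\cG$-cocycle $\sigma$
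on $M$. The normal bundle of any $\cG$-cocycle has a formal CR structure with positive form.
For $\sigma$, its complex bundle is $f^*E\cong E$. So there is an isomorphism
$\mu:TM\to\nu(\sigma)$ of formal CR structures.

Apply Theorem~\ref{thm:haefliger} to $(\sigma,\mu)$. The atlas $\sigma_1$ defines a Sasakian
structure on $M$, and pulling back by the isomorphisms $\mu_t$ gives the required homotopy.
\end{proof}

\section{Existence of CR structures}
\label{sec:main}

The preceding sections allow us to treat integrability and the contact distribution
separately. We first solve the integrability equations while letting the distribution move
within its formal homotopy class. The distribution so obtained need not be isomorphic to $H$,
since Gray's stability theorem fails on open manifolds. But integrability is a local
condition, so a contact immersion is enough to bring the solution back to $H$.

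\subsection{Statement of the existence theorems}

\begin{theorem}
\label{thm:main}
Let $H$ be a cooriented contact distribution on an open manifold $M$. Then $H$ carries a
Sasakian structure. In particular, it carries an integrable strongly pseudoconvex CR
structure.
\end{theorem}

\begin{theorem}
\label{thm:signature}
Let $H$ be as above. Every adapted complex structure on $H$, with Levi form of any signature,
is homotopic through adapted complex structures on $H$ to an integrable one.
\end{theorem}

Theorem~\ref{thm:signature} is a consequence of the following description of Levi
nondegenerate hypersurfaces.

\begin{theorem}
\label{thm:hypersurface}
Let $J$ be adapted to $H$, let $Y$ be a complex manifold of dimension $n+1$, and let
$f:M\to Y$ be continuous. The following are equivalent.
\begin{enumerate}
\item[(a)] The complex bundles $f^*TY$ and $(H,J)\oplus\C$ are isomorphic.
\item[(b)] The map $f$ is homotopic to an immersion whose complex tangent distribution is
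$H$, and whose induced CR structure is homotopic to $J$ through adapted complex structures.
\end{enumerate}
\end{theorem}

Applying Theorem~\ref{thm:main} to a punctured manifold gives a statement about closed ones.

\begin{corollary}
\label{cor:closed}
A closed connected cooriented contact manifold is Sasakian on the complement of any one
point.
\end{corollary}

\begin{remark}
The point cannot be restored in general, as the tori mentioned in the introduction show. Nor
can the contact form of the Sasakian structure be prescribed in Theorem~\ref{thm:main}, since a
Reeb flow with a hyperbolic closed orbit preserves no metric. We make no claim that the
Sasakian metric is complete.
\end{remark}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an adapted complex structure $J$ on $H$ with positive Levi form. By
Proposition~\ref{prop:weak}, its formal CR structure is homotopic to that of a Sasakian
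structure $(H',J')$ on $M$. Let $\eta'$ be a contact form for $H'$ whose Reeb field preserves
$J'$. Proposition~\ref{prop:pullback} gives a contact immersion $g:(M,H)\to(M,H')$. Then
$g^*\eta'$ is a positive multiple of $\eta$, and $g^*J'$ is a strongly pseudoconvex CR structure
on $H$ preserved by the Reeb field of $g^*\eta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hypersurface}]
Along an immersion as in (b), the quotient of $TY$ by $H$ is the complexification of the trivial
line bundle $TM/H$. This gives (a).

Conversely, assume (a). The isomorphism restricts to a monomorphism $TM=H\oplus\R T\to TY$ over
$f$, which identifies $(H,J)$ with the complex tangent space of its image. The Levi form of an
immersion depends only on its $2$-jet. Over a fixed injective $1$-jet, it is an affine function of
the second derivatives, and it takes every Hermitian form as a value. Our monomorphism therefore
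lifts to a section of the bundle of $2$-jets whose Levi form is that of $J$.

The $2$-jets of immersions with nondegenerate Levi form make up an open relation, invariant under
diffeomorphisms of $M$. On an open manifold, every section of such a relation is homotopic within
it to the jet of a map; this is Gromov's theorem \cite{Gr}, \cite[\S7.2]{EM}. We obtain a Levi
nondegenerate immersion $f'\simeq f$, whose induced CR structure $(H',J')$ has formal CR structure
homotopic to that of $(H,J)$. If $g$ is the contact immersion of
Proposition~\ref{prop:pullback}, then $f'\circ g$ satisfies (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signature}]
Let $J$ be adapted to $H$. The tangent bundle of $Y=M\times\R$ is the real bundle underlying
$(H,J)\oplus\C$. By Proposition~\ref{prop:realize}, with $n+1$ in place of $n$, and
Theorem~\ref{thm:haefliger}, $Y$ has a complex structure whose tangent bundle is isomorphic to
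$(H,J)\oplus\C$. (This also follows from \cite{GLA}.) Apply Theorem~\ref{thm:hypersurface} to the
inclusion of $M\times\{0\}$.
\end{proof}

\end{document}
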